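\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\D}{{\mathcal{D}}}
\newcommand{\Er}{{\mathcal{E}}}
\newcommand{\U}{{\mathcal{U}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{The endpoint Strichartz estimate on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every flat torus, in every dimension $d$, the Schr\"odinger flow maps $L^2$ into weak $L^{2(d+2)/d}$ with no loss of derivatives. This implies the scale-invariant Strichartz estimates above the critical exponent, the conjectured logarithmic bound at that exponent, and Bourgain's conjecture that there is no loss below it.
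\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\R^d$ be a lattice of full rank and let $\T_\Gamma:=\R^d/\Gamma$. Space-time estimates for the linear Schr\"odinger equation on $\T_\Gamma$ change character at the exponent
$$
p:=\tfrac{2(d+2)}d=2q,\qtq{where} q:=1+\tfrac2d.
$$
Killip and Vi\c{s}an \cite{KV} proved the scale-invariant $L^r_{t,x}$ estimate on rectangular tori for every $r>p$. At $r=p$ that estimate is false on the square torus. Our main result is that its weak-type form is true.

\begin{theorem}[Endpoint Strichartz estimate]\label{T:main}
For every $d\geq1$ and $u_0\in L^2(\T_\Gamma)$,
$$
\|e^{it\Delta}u_0\|_{L^{p,\infty}([0,1]\times\T_\Gamma)}\lesssim_\Gamma\|u_0\|_{L^2(\T_\Gamma)}.
$$
\end{theorem}

If $\widehat{u_0}$ is supported on $M$ points, then $|e^{it\Delta}u_0|\lesssim M^{1/2}\|u_0\|_2$. Integrating the distribution function therefore gives the following.

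\begin{corollary}\label{C:main}
If $\widehat{u_0}$ is supported on $M\geq2$ points, then
$$
\|e^{it\Delta}u_0\|_{L^r([0,1]\times\T_\Gamma)}\lesssim_{\Gamma,r}\|u_0\|_2\times
\begin{cases}1,&r<p,\\ (\log M)^{1/p},&r=p,\\ M^{\frac12-\frac p{2r}},&r>p.\end{cases}
$$
\end{corollary}

For $M\sim N^d$, the third line is the main theorem of \cite{KV}. The power of the logarithm is sharp on the square torus, as the major arcs of the quadratic Weyl sum show; see \cite{B}. The first line was conjectured by Bourgain \cite{B}, and the second is posed as a conjecture in \cite{DFGGL}.

The closest earlier results for $r\leq p$ are these.\\
$\bullet$\;Bourgain and Demeter \cite{BD} obtained the bound $N^\eps$ for data at frequencies $\leq N$, in all dimensions.\\
$\bullet$\;For $d=1$, Guth, Maldague, and Wang \cite{GMW} reduced the loss to a power of $\log N$. Deng, Fan, Guo, Guo, and Luo \cite{DFGGL} then proved Theorem~\ref{T:main} for $d=1$; Li and Yung \cite{LY} found the sharp logarithm independently. Du \cite{Du} proved the corresponding decoupling inequality for the parabola.\\
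$\bullet$\;For $d=2$, Herr and Kwak \cite{HK} proved the sharp $L^4$ bound $(\log M)^{1/4}$ on the square torus. Wang and Xiong \cite{WX} obtained $(\log M)^{1/2}$ on irrational rectangular tori.

To our knowledge, Theorem~\ref{T:main} and the case $2<r<p$ of the corollary are new for all $d\geq2$, and no logarithmic bound was known for $d\geq3$.

We argue by induction on the dimension. Frequencies near a hyperplane can be decoupled at bounded cost, so the scales that matter are those at which the frequencies spread away from all hyperplanes. Section~\ref{S:towers} marks these scales. Section~\ref{S:overlap} shows that each marked scale makes it much rarer for different frequency pieces to be large together. When the marks are closely spaced, this and a $TT^*$ argument give a gain (Section~\ref{S:close}). When they are far apart, it gives a gain by itself (Section~\ref{S:far}). As in \cite{DFGGL}, the outcome is an inequality $D\leq C+\frac12D$ for the best constant.

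\subsection{Notation and useful lemmas}
We write $z=(t,x)\in\R^{1+d}$ and $e(y)=e^{2\pi iy}$. The time frequency is $\nu$, and \emph{spectrum} means Fourier support. Positive constants $c,C$ may change from line to line.

Let $\D_k$ be the set of dyadic subcubes of $[0,1)^d$ of side $2^{-k}$; we call $k$ their \emph{level}. A cube $\tau$ has side $\ell_\tau$, center $\xi_\tau$, and \emph{cap} $\{(\nu,\xi):\xi\in\bar\tau,\ |\nu-|\xi|^2|\leq\ell_\tau^2\}$. A function in $L^2(\R^{1+d})$ is \emph{adapted} to $\tau$ if $|\xi-\xi_\tau|\lesssim\ell_\tau$ and $|\nu-|\xi|^2|\lesssim\ell_\tau^2$ on its spectrum. For cubes of one level, our estimates pass from caps to adapted functions by a finite smooth partition, Galilei boosts, and modulations in time. Parabolic rescaling turns any cube into the unit cube.

Fix $E\geq10d$, which is left unchanged when the dimension is lowered, and put
$$
|z|_\tau:=\ell_\tau^2|t|+\ell_\tau|x+2t\xi_\tau|,\qquad \omega_\tau(z):=\ell_\tau^{d+2}(1+|z|_\tau)^{-E}.
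$$
A weight $w>0$ is \emph{$\tau$-slow} if $w(z+y)\lesssim(1+|y|_\tau)^Ew(z)$. If $\tau\subset\sigma$, then $|z|_\tau\lesssim(\ell_\tau/\ell_\sigma)|z|_\sigma$; hence $\tau$-slow weights are $\sigma$-slow and $\omega_\tau*\omega_\sigma\lesssim\omega_\tau$. If $f_\tau$ is adapted to $\tau$, then $|f_\tau|^2\lesssim|f_\tau|^2*\omega_\tau$ and the right side is $\tau$-slow.

Given a lattice tiling by parallelepipeds $T$ with centers $z_T$, we use Schwartz cutoffs $\psi_T\geq0$ with $\sum\psi_T=1$, $\psi_T\gtrsim1$ on $T$, and spectrum in a small multiple of the dual box. The \emph{$\tau$-tiles} are translates of a parallelepiped comparable to $\{|z|_\tau\leq1\}$.

We need two results from the literature. The decoupling theorem \cite{BD} says that for functions adapted to the cubes of $\D_k$ and every $\eta>0$,
\begin{equation}\label{BD}
\Bigl\|\sum f_\tau\Bigr\|_p^2\lesssim_\eta2^{\eta k}\sum\|f_\tau\|_p^2.
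\end{equation}
Next, let $\U h(z):=\int h(\xi)e(x\cdot\xi+t|\xi|^2)\,d\xi$, with $h$ supported in a fixed ball. There are $q_1<q$ and $c>0$ so that
\begin{equation}\label{ext}
\|\U h\|_{2q_1}\lesssim\|h\|_\infty,\qquad
\|\U h\|_p\lesssim\|h\|_2^{1-c}\Bigl(\sup_{I}|I|^{-\frac12}\|h\|_{L^1(I)}\Bigr)^c\leq\|h\|_2,
\end{equation}
where $I$ ranges over cubes. See \cite{Z,Tao} for the first estimate and \cite{CK,MVV,BV} for the second.

We will also consider the weighted inequality
\begin{equation}\label{W}
\int\Bigl|\sum f_\tau\Bigr|^{2s}\Bigl(\sum m_\tau w_\tau\Bigr)^{-\alpha}\leq B\sum m_\tau^{1-s}\int|f_\tau|^{2s}w_\tau^{-\alpha},
\end{equation}
for all adapted $f_\tau$, all $\tau$-slow $w_\tau$, and all $m_\tau>0$ with $\sum m_\tau\leq1$. Here $0\leq\alpha\leq s-1$. It can be iterated, by giving an intermediate cube $\sigma$ the mass $m_\sigma=\sum_{\tau\subset\sigma}m_\tau$ and the weight $m_\sigma^{-1}\sum_{\tau\subset\sigma}m_\tau w_\tau$. Note that H\"older's inequality gives
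\begin{equation}\label{Holder}
\Bigl(\sum|f_\tau|^2\Bigr)^s\Bigl(\sum m_\tau w_\tau\Bigr)^{-\alpha}\leq\sum m_\tau^{1-s}|f_\tau|^{2s}w_\tau^{-\alpha}.
\end{equation}

The theorem that we prove by induction is the following. Part (a) is formulated as in \cite{Du}.

\begin{theorem}\label{T:dec}
Let $f=\sum_{\theta\in\D_K}f_\theta$ with $f_\theta$ adapted to $\theta$. Uniformly in $K$:\\
{\upshape(a)} We have
\begin{equation}\label{dec}
\bigl\||f|^2\bigr\|_{L^{q,\infty}}\leq C\Bigl(\sum\|f_\theta\|_\infty^2\Bigr)^{1-\frac1q}\Bigl(\sum\|f_\theta\|_2^2\Bigr)^{\frac1q}.
\end{equation}
{\upshape(b)} If $1<s<q$ and $\alpha>0$ is sufficiently small, then \eqref{W} holds on $\D_K$ with $B\lesssim1$.
\end{theorem}

When $d\geq2$, we assume from now on that Theorem~\ref{T:dec} holds in dimension $d-1$. We close with a version of the refined decoupling inequality of \cite{GIOW}.

\begin{lemma}\label{L:refined}
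On $\D_k$, \eqref{W} holds with $s=q$, $\alpha=q-1$, and $B\lesssim_\eta2^{\eta k}$.
\end{lemma}

\begin{proof}
Let $\sigma\in\D_j$ and $j'=\lfloor\frac{j+k}2\rfloor$. The weights $w_\tau$ with $\tau\subset\sigma$ vary slowly with respect to the box $|t|\leq2^{j+k}$, $|x+2t\xi_\sigma|\leq2^k$. Cutoffs to translates of this box preserve adaptedness at level $j'$. Applying \eqref{BD} on each translate, followed by \eqref{Holder} for the local norms, takes us from level $j$ to level $j'$. After $O_\eta(1)$ such steps we are within $\eta k+2$ levels of $k$. Cauchy--Schwarz and \eqref{Holder} finish the proof.
\end{proof}

\section{Towers and square functions}\label{S:towers}

Our first lemma is a geometric analogue of approximately stable committee selection \cite{JMW}.

\begin{lemma}\label{L:committee}
There is $J=J(d)$ so that for every finitely supported probability measure $m$ on $\R^d$, some union $X$ of $J$ hyperplanes obeys
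$$
m\bigl\{\xi:(d+1)\dist(\xi,H)<\dist(\xi,X)\bigr\}\leq\tfrac12\qtq{for all hyperplanes}H.
$$
\end{lemma}

\begin{proof}
Fix $0<\eps<4^{-d-1}/(d+1)$. Let $\mathbf H$ be a hyperplane through $d$ independent samples of $m$, chosen by a fixed rule. Let $\delta(\xi)$ be the least number such that $\dist(\xi,\mathbf H)\leq\delta(\xi)$ has probability at least $\eps$. If $(1-\eps)^J\leq\frac14$, some realization of $J$ independent copies of $\mathbf H$ has $\dist(\xi,X)\leq\delta(\xi)$ off a set of mass $\frac14$.

Suppose that $\{(d+1)\dist(\xi,H)<\delta(\xi)\}$ had mass exceeding $\frac14$. By the choice of $\eps$, it would contain samples $\xi_0,\dots,\xi_d$, each at distance at least $\delta(\xi_i)>0$ from a hyperplane through the others. These form a simplex whose barycentric coordinates obey $|\nabla b_i|\leq1/\delta(\xi_i)$. The signed distance $\phi=\sum\phi(\xi_i)b_i$ to $H$ would then have $|\nabla\phi|<1$, which is absurd.
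\end{proof}

Fix $K$. To build a \emph{tower}, assign a union $X$ of $J$ hyperplanes to the unit cube. Its \emph{children} are the maximal proper dyadic subcubes $\tau$ of level at most $K$ with $\dist(\tau,X)\geq30d^2\ell_\tau$. Assign $J$ hyperplanes to each child and repeat. All cubes that arise as children are called \emph{marked}. We write $M(\tau)$ for the set of levels of the marked cubes containing $\tau$, call its elements the \emph{marks} of $\tau$, and put $n(\tau):=\#M(\tau)$. A tower induces a tower in any cube $\sigma$, with counting function $n(\tau)-n(\sigma)$.

Let $m$ be a probability measure on the centers of $\D_K$ and let $m_\tau:=m(\tau)$. Say that $\tau$ is \emph{near} $H$ if $\dist(\tau,H)\leq10d\ell_\tau$; this property passes to ancestors. A tower is \emph{balanced} if, in every marked cube, the children near any one hyperplane carry at most half of the mass. Balanced towers exist by Lemma~\ref{L:committee}, and they induce balanced towers in subcubes. In a balanced tower,
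\begin{equation}\label{mass}
\sum\bigl\{m_\tau:\tau\in\D_k\text{ is near }H\text{ and }n(\tau)\geq n\bigr\}\leq2^{1-n}.
\end{equation}

A family of cubes of one level is \emph{flat} if they all lie within $O(\ell_\tau)$ of a hyperplane.

\begin{lemma}\label{L:flat}
There are $s_1>q$ and $0<\alpha<s_1-q$ so that \eqref{W} holds with $s=s_1$\\
{\upshape(a)} for flat families, with $B\lesssim1$;\\
{\upshape(b)} for the children of one cube, with $B\lesssim1$, provided $w_\tau\equiv1$ and $f_\tau$ has spatial spectrum in $2\tau$;\\
{\upshape(c)} for $\{\tau\in\D_k:n(\tau)\leq n\}$, in any tower, with $B=C^{n+1}$.
\end{lemma}

\begin{proof}
When $d=1$, a flat family has boundedly many members and (a) follows from \eqref{Holder}. Otherwise take $q<s_1<1+\frac2{d-1}$. After a rotation and a boost, the hyperplane is $\{\xi_d=0\}$. For fixed $x_d$, the functions and weights are adapted and slow in dimension $d-1$, with boundedly many over each $(d-1)$-cube. So (a) follows from the induction hypothesis.

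Now consider the children of a cube. With at most $2^d$ exceptions, each lies at distance between $30d^2\ell_\tau$ and $C\ell_\tau$ from the closest of the assigned hyperplanes. By \eqref{Holder}, we may assume that this is always the same hyperplane $H$. Let $f^{(j)}$ be the contribution of the children of level $j$. Its spatial spectrum is at distance $\sim2^{-j}$ from $H$, so Littlewood--Paley theory in the normal direction gives
$$
\int\Bigl|\sum f^{(j)}\Bigr|^{2s_1}w^{-\alpha}\lesssim\int\Bigl(\sum|f^{(j)}|^2\Bigr)^{s_1}w^{-\alpha},\qquad w=\sum m_\tau w_\tau.
$$
In case (c), we first localize in $x$ at scale $2^k$, on which $w$ varies slowly; only $j\leq k$ occur. Now apply \eqref{Holder} and (a). This proves (b). For (c), the cubes of $\D_k$ lying in no child form $J$ flat families, and it remains to iterate at most $n+1$ times.
\end{proof}

A \emph{normalized family} on $S\subset\D_K$ consists of functions $f_\theta$, $\theta\in S$, with spectra in their caps, and a number $V>0$, such that
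$$
|f_\theta|^2\leq m_\theta\qtq{and}\|f_\theta\|_2^2\leq m_\theta V.
$$
We then write $f=\sum f_\theta$, $F=|f|^2$, $f_\tau=\sum_{\theta\subset\tau}f_\theta$, $F_\tau=|f_\tau|^2$, and
$$
r_\tau:=m_\tau^{-1}F_\tau*\omega_\tau,\qquad g_k:=\sum_{\tau\in\D_k}m_\tau r_\tau,\qquad g:=g_K.
$$
The sums over $\tau\subset\sigma$ only are denoted $g_{k,\sigma}$ and $g_\sigma$. Cubes containing no element of $S$ are always ignored. By local orthogonality, the average of $F$ over a cube of side $2^k$ containing $z$ is $O(g_k(z))$. This is also true of averages against Schwartz functions and of averages at fixed time.

Put $[G]_s:=V^{-1/s}\|G\|_{L^{s,\infty}}$ and $[G]:=[G]_q$; for $s>1$, these are equivalent to norms. The symbols $\Er(B)$ and $\Er_s(B)$ denote nonnegative functions with $[\,\cdot\,]\lesssim B$ and $[\,\cdot\,]_s\lesssim B$, respectively. Note that $g\lesssim1$ and $[g]\lesssim1$. Finally, let
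$$
D(S,\sigma):=\sup\frac{[F_\sigma]}{m_\sigma}\qtq{and}D_k=D_k(S):=1+\max_{\sigma\in\D_k}D(S,\sigma),
$$
where the supremum is over all normalized families on $S$. The letter $D$ denotes an upper bound for all the $D_k$.

Given a collection of $\tau$-tiles for each $\tau\in\D_k$, the associated \emph{part} of $f$ is $\tilde f=\sum\tilde f_\tau$, where $\tilde f_\tau=\sum_T\psi_Tf_\tau$. It obeys $|\tilde f_\tau|\leq|f_\tau|$ and
\begin{equation}\label{part}
|\tilde f_\tau(z)|^2\lesssim m_\tau\sum_Tr_\tau(z_T)(1+|z-z_T|_\tau)^{-2E}.
\end{equation}
We call $r_\tau(z_T)$ the \emph{height} of $T$. As $[r_\tau]\lesssim D_k$, a part with heights at least $a$ obeys
\begin{equation}\label{tall}
\|\tilde f\|_2^2\lesssim\sum\|\tilde f_\tau\|_2^2\lesssim a^{1-q}D_k^qV.
\end{equation}

Part (b) of the next lemma is a velocity averaging estimate \cite{GLPS}. It plays the role of the high lemma of \cite{GMW}.

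\begin{lemma}\label{L:square}
{\upshape(a)} If $n(\tau)\leq n$ for all $\tau\in\D_k$, then for $A\geq1$,
$$
F\leq Ag_k+\Er(C^nA^{-c}D_k).
$$
If instead these cubes form a flat family of mass $\mu$, the error is $\Er(\mu A^{-c}D_k)$.\\
{\upshape(b)} If the cubes of $\D_k$ near any one hyperplane have mass at most $\mu$, then
$$
g_k\leq Cg+\Er(\mu^cD_k).
$$
{\upshape(c)} We have $D_0\lesssim_\eta2^{\eta k}D_k$. If the children $\tau$ of the unit cube cover $S$, then $D_0\lesssim1+\max D(S,\tau)$.
\end{lemma}

\begin{proof}
(a) Split $f$ at height $a$. Use \eqref{tall} on the tall part, and Lemma~\ref{L:flat} with $w_\tau=r_\tau$ on the short part. Since $\int\min(r_\tau,a)^{s_1-\alpha}\lesssim a^{s_1-\alpha-q}D_k^qV$, we get
$$
|\{F\sim\lambda,\ F>Ag_k\}|\lesssim\bigl[(a/\lambda)^{1-q}+C^nA^{-\alpha}(a/\lambda)^{s_1-\alpha-q}\bigr](D_k/\lambda)^qV.
$$
Take $a/\lambda$ to be a small power of $A$. For a flat family, first renormalize $m$ on it.

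(b) The terms $f_\theta\bar f_{\theta'}$ of $F_\tau$ with $\theta,\theta'$ equal or adjacent contribute $O(g)$ to $g_k$. All other terms have spectrum in the cone
$$
\{(\nu,\zeta):|\nu-2\xi_\tau\cdot\zeta|\leq3d\ell_\tau|\zeta|\}.
$$
Let $\Pi_\tau$ be a smooth homogeneous multiplier equal to one on this cone and supported in the cone of twice the aperture. After a linear change of variables it does not depend on $\tau$, so it is uniformly bounded on $L^s$ for $1<s<\infty$. Thus $(u_\tau)\mapsto\sum m_\tau\Pi_\tau u_\tau$ is bounded from $L^s(m\otimes dz)$ to $L^s$. For $s=2$ its norm is $O(\mu^{1/2})$, because a given frequency is seen only by cubes near one hyperplane. Real interpolation gives (b).

(c) Let $\widehat{\phi_\tau}$ be a smooth cutoff to a slight enlargement of the cap, and consider
\begin{equation}\label{synth}
\mathcal S(u_\tau):=\sum\sqrt{m_\tau}\,u_\tau*\phi_\tau.
\end{equation}
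This maps $L^2(m\otimes dz)$ to $L^2$. Interpolate with Lemma~\ref{L:flat}(b), or with \eqref{BD} and the trivial $L^\infty$ estimate, to obtain a bound on $L^{p,\infty}$. Then take $u_\tau=f_\tau/\sqrt{m_\tau}$.
\end{proof}

In Sections~\ref{S:overlap}--\ref{S:far}, the tower is balanced.

\section{An overlap estimate}\label{S:overlap}

For a finite $M\subset\Z$, let $|M|_L$ be $L$ times the least number of intervals of $L$ consecutive integers needed to cover $M$. Put $\Phi(y):=y/(1+y)$.

\begin{proposition}\label{P:overlap}
Let $2k\leq K$ and $k\leq k'\leq K$. Suppose that $|M(\sigma)|_L\geq N$ for all $\sigma\in\D_k$, and put $G_\sigma:=g_{k',\sigma}/m_\sigma$. Then for $1<s\leq q$, $h>0$, and $0<\rho<1$,
$$
\Bigl|\Bigl\{\sum_{\sigma\in\D_k}m_\sigma\Phi(G_\sigma/h)>\rho+Cg/h\Bigr\}\Bigr|\lesssim_{s,P}\rho^{-3P}\kappa\,(D_{k'}/h)^sV
$$
with either of the following choices:\\
{\upshape(a)} $\kappa=2^{-c_0N}$ and $P=P(L)$, where $c_0>0$ depends only on $d$;\\
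{\upshape(b)} $\kappa=2^{-N+\eps k}$ and $P=P(L,\eps)$, for any $\eps>0$.
\end{proposition}

It is essential that $c_0$ does not depend on $L$. The mechanism is that waves traveling at different velocities are seldom in phase, as in the $L^2$-flattening of measures \cite{Ts,Kh}. We begin with a single scale.

\begin{lemma}\label{L:step}
Let $P$ be large, $\delta=P^{-1/2}$, $\gamma=\delta\sqrt{\log P}$, and $|\zeta_0|\sim1$. Suppose that $\|u_i\|_P\leq1$ and that $u_i$ has spectrum in $\{|\zeta-\zeta_0|\leq4^{-P},\ |\nu-2\xi_i\cdot\zeta|\lesssim\delta\ell_i\}$.\\
{\upshape(a)} If each of $\xi_0,\dots,\xi_d$ is at distance at least $\ell_i$ from a hyperplane through the others, then $\|\frac1{d+1}\sum u_i\|_P^P\lesssim\gamma^{1/(d+1)}$.\\
{\upshape(b)} If $|\zeta_0\cdot(\xi_0-\xi_1)|\gtrsim\ell_0+\ell_1+2^{-P}|\xi_0-\xi_1|$, then $\|\frac12(u_0+u_1)\|_P^P\lesssim\gamma$.\\
The implicit constants do not depend on $P$.
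\end{lemma}

\begin{proof}
Suppose that $\|u\|_P\leq1$ and that the frequencies of $y\mapsto u(z+yv)$ lie within $O(\delta/T)$ of $b$. We claim that
\begin{equation}\label{sup}
\int\sup_{|y|\leq T}|u(z+yv)|^P\,dz\lesssim1,
\end{equation}
and that outside a set on which $\int|u|^P\leq2^{-P}$,
\begin{equation}\label{rotate}
u(z+yv)=e(by)u(z)(1+O(\delta))\qtq{for all}|y|\leq T.
\end{equation}
We may take $b=0$. Bernstein's inequality gives $\|\partial_v^ju\|_P\lesssim(\delta/T)^j$ for $j=1,2$. The case $j=1$ and Chebyshev's inequality give \eqref{rotate}. As $\int\partial_v^2|u|^P=0$, the case $j=2$ gives $(P-1)\int|u|^{P-2}(\partial_v|u|)^2\lesssim(\delta/T)^2$. By Cauchy--Schwarz, $\|\partial_v|u|^P\|_1\lesssim\sqrt P\delta/T=1/T$, and \eqref{sup} follows.

Let $\bar u$ be the average in (a) or (b), and let $U=\max|u_i|$. The set where $|\bar u|^P\leq U^P/P$ contributes $O(1/P)$. Elsewhere, $|\bar u|\geq(1-\frac{\log P}P)U$. This forces $|u_i-u_j|\lesssim\gamma U$ and $|u_i|=(1+O(\frac{\log P}P))U$. The arithmetic and geometric means of the $|u_i|$ then agree to second order, so $|\bar u|^P$ is bounded by a constant times the geometric mean of the $|u_i|^P$. By H\"older's inequality, we may discard the exceptional sets in any bounded number of uses of \eqref{rotate}. Call what remains $\Omega$, and put $v_i=(1,-2\xi_i)$.

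(b) Let $T=|\zeta_0\cdot(\xi_0-\xi_1)|^{-1}$. Along a segment $z+[-T,T]v_0$ with $z\in\Omega$, \eqref{rotate} shows that $u_1/u_0$ rotates at speed $\sim1/T$, up to an error $O(\delta)$. So $\Omega$ has density $O(\gamma)$ on every such segment, and \eqref{sup} gives $\int_\Omega|u_0|^P\lesssim\gamma$. The same holds for $u_1$.

(a) Tile $\R^{1+d}$ by parallelepipeds $Q$ with edges $v_i/\ell_i$. Using barycentric coordinates, one sees that every unit spatial vector lies in $Q-Q$. Split the circle into arcs $I$ of length $\sim\gamma$, and let $\Omega_I=\Omega\cap\{\arg u_0\in I\}$. By \eqref{rotate} with $v=(0,\zeta_0)$ and $T=1$, the set $\Omega_I$ has density $O(\gamma)$ on unit segments parallel to $v$, and hence in each $Q$.

Define $\varphi_{i,I}$ on each fiber of $Q$ parallel to $v_i$ to be the supremum of $|u_i|^P$ over that fiber if it meets $\Omega_I$, and zero otherwise. By \eqref{rotate}, a fiber meets only $O(1)$ of the sets $\Omega_I$. Thus $\sum_I\int\varphi_{i,I}\lesssim1$ by \eqref{sup}. The H\"older and Loomis--Whitney inequalities give
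$$
\int_{Q\cap\Omega_I}\prod_i\varphi_{i,I}^{\frac1{d+1}}\leq\Bigl(\frac{|Q\cap\Omega_I|}{|Q|}\prod_i\int_Q\varphi_{i,I}\Bigr)^{\frac1{d+1}}.
$$
Summing over $Q$ and $I$ with H\"older's inequality proves (a).
\end{proof}

Let $\Pi^A_\sigma$ be the multiplier $\Pi_\sigma$ with its aperture multiplied by $A$.

\begin{lemma}\label{L:flatten}
With $\kappa$ and a suitable $P$ as in Proposition~\ref{P:overlap}, and with $A=2^{N/P}$, there is $P_1\in[P,3P]$ so that
$$
\Bigl\|\sum_{\sigma\in\D_k}m_\sigma\Pi_\sigma^Au_\sigma\Bigr\|_{P_1}^{P_1}\lesssim_P\kappa\sum_{\sigma\in\D_k}m_\sigma\|u_\sigma\|_{P_1}^{P_1}.
$$
\end{lemma}

\begin{proof}
Let $\eps$ be small; for (a) we take $\eps=\frac1{100}$. Choose $n_0$ with $(d+1)2^{-n_0}\leq\eps$, then a large integer $l\geq(n_0+1)L/\eps$, and put $P=4^l$.

Suppose first that $\|u_\sigma\|_P\leq1$ and that $u_\sigma$ has spectrum in the support of $\Pi^A_\sigma$ and in $\{|\zeta-\zeta_0|\leq4^{-P}\}$, where $|\zeta_0|\sim1$. For a larger cube $\pi$, put $u_\pi=m_\pi^{-1}\sum_{\sigma\subset\pi}m_\sigma u_\sigma$.

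Divide the chain of marked cubes containing a point into \emph{steps}, starting at the first one. A step from $\pi$ descends $n_0$ generations to a marked cube $\tau$, and ends at the first marked cube $\pi'$ with $\ell_{\pi'}\leq2^{-l}\ell_\tau$. It is \emph{complete} if $\pi'$ exists and $\ell_{\pi'}\geq A2^{-k}$. It is \emph{long} if $\ell_\tau<2^{-P}\ell_\pi$. One step accounts for at most $l+(n_0+1)L$ of $|M(\sigma)|_L$. So each $\sigma$ has at least $(1-2\eps)N/l-O(1)$ complete steps, of which at most $k/P$ are long.

Sample $\xi$ from $m$ conditioned on $\pi$. Put $u_\xi=u_{\pi'}$ if its step from $\pi$ is complete and $u_\xi=0$ otherwise. As long as all $\sigma\subset\pi$ have a further complete step, $u_\pi$ is the expectation of $u_\xi$. It is therefore also the expectation of the average over $d+1$, or two, independent samples. As the tower is balanced, the cubes $\tau$ near a given hyperplane have conditional mass at most $2^{-n_0}$. Thus, with probability at least $1-\eps$, either one of the $d+1$ sampled functions is zero or Lemma~\ref{L:step}(a) applies with $\ell_i=\ell_{\tau_i}$. For $l$ large, Minkowski's inequality gives
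$$
\|u_\pi\|_P\leq\bigl(\eps+(1-\eps)(C\gamma)^{\frac1{(d+1)P}}\bigr)\max\|u_{\pi'}\|_P\leq2^{-\frac{(1-3\eps)l}{(d+1)P}}\max\|u_{\pi'}\|_P.
$$
Iterating yields $\|\sum m_\sigma u_\sigma\|_P^P\lesssim_P2^{-cN}$ with $c=c(d)$.

For (b), suppose that $\|u_{\pi'}\|_P\leq B$ after every step and $\|u_{\pi'}\|_P\leq2^{-l/P}B$ after long ones. Take two samples. If both steps are long, or one function is zero, their average has norm at most $2^{-l/P}B$. Otherwise Lemma~\ref{L:step}(b) applies, outside an event of probability $\eps$. Hence $\|u_\pi\|_P\leq2^{-(1-3\eps)l/P}B$. By induction, if all $\sigma\subset\pi$ have $a$ further complete steps, at most $b$ of them long, then $\|u_\pi\|_P^P\leq2^{-(1-3\eps)al+bl}$. This gives $\|\sum m_\sigma u_\sigma\|_P^P\lesssim_P2^{-N+O(\eps)k}$.

It remains to remove our assumptions on $u_\sigma$. Let $\Delta_j$ be the spatial Littlewood--Paley projections and consider
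$$
(u_{\sigma,j})\mapsto\Bigl(\Delta_j\sum_\sigma m_\sigma\Pi_\sigma^Au_{\sigma,j}\Bigr)_{j\in\Z}.
$$
By a dilation and a partition into $O_P(1)$ frequency pieces, each component has norm $O_P(\kappa^{1/P})$ from $\ell^\infty L^P$ to $L^P$. It is trivially bounded from $\ell^1(m;L^P)$ to $L^P$. So the operator has norm $O_P(\kappa^{(1-1/P)/P})$ from $L^P(m\otimes dz;\ell^P)$ to $L^P(\ell^P)$. By vector-valued Calder\'on--Zygmund theory, it is also bounded from $L^{P^2}(m\otimes dz;\ell^b)$ to $L^{P^2}(\ell^b)$, where $\frac12=\frac1{3P}+\frac2{3b}$. Interpolating with weights $\frac13$ and $\frac23$ gives an $\ell^2$-valued bound at $P_1=3P/(1+2/P)$, whose $P_1$-th power is $O_P(\kappa^{1-O(1/P)})$. The Littlewood--Paley inequality completes the proof, after we adjust $c_0$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:overlap}]
Truncation by $\Phi$ destroys the conical spectrum. We use the heat flow to build a majorant that nearly restores it. Fix $\sigma$ and write $G=G_\sigma/h$, $\partial=\partial_t-2\xi_\sigma\cdot\nabla$, and $B=D_{k'}/h$. Interpolating with $L^1$ gives $[G]_s\lesssim B$.

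Let $f_\theta'$ have Fourier transform $4^K(\nu-|\xi|^2)\widehat{f_\theta}$. Up to a constant, this is again a normalized family. The local conservation of mass reads
$$
\partial F_\tau=2\dv\operatorname{Re}\bigl[\bar f_\tau(\tfrac{\nabla}{2\pi i}-\xi_\sigma)f_\tau\bigr]+O(4^{-K}|f_\tau f_\tau'|).
$$
Consequently, $\partial G=\dv Y+Y_0$ with $|Y|\lesssim2^{-k}G$ and $[Y_0]_s\lesssim4^{-K}B$.

Let $G_y=e^{y\Delta}G$, where $\Delta$ acts in $x$. Then
\begin{equation}\label{Ito}
(\partial_y-\Delta)\Phi(G_y)=2|\nabla G_y|^2(1+G_y)^{-3}\geq0.
\end{equation}
Integrate $\partial_ye^{y\Delta}\Phi(G_y)$ over $[0,4^K]$, and use local orthogonality at the upper endpoint. This gives
$$
\Phi(G)\leq\frac{Cg_\sigma}{m_\sigma h}+H_\sigma,\qquad H_\sigma:=-2\int_0^{4^K}\dv e^{y\Delta}\bigl[\Phi'(G_y)\nabla G_y\bigr]\,dy.
$$
Moreover, $\partial H_\sigma=\dv(Z+Z_0)$, where
$$
Z:=-2\int_0^{4^K}\nabla e^{y\Delta}\bigl[\Phi'(G_y)e^{y\Delta}\dv Y\bigr]\,dy
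$$
and $Z_0$ is defined with $Y_0$ in place of $\dv Y$. Clearly $[Z_0]_s\lesssim2^{-K}B$. The Littlewood--Paley $g$-function estimate and its dual give $[H_\sigma]_s+2^k[Z]_s\lesssim B$.

Integrating \eqref{Ito} against a cutoff shows that $|\nabla G_y|^2(1+G_y)^{-3}\,dx\,dy$ is a parabolic Carleson measure, uniformly over all $G\geq0$. Apply this also to the functions $CG+2^kY_i$, which are comparable to $G$. As $(\Phi')^2\leq(1+G_y)^{-3}$, the Carleson measure criterion \cite{CMS} shows that $H_\sigma$ and $2^kZ$ are bounded in $L^\infty_t\mathrm{BMO}_x$. The sharp maximal function inequality now gives
$$
\|H_\sigma\|_{P_1}^{P_1}+\|2^kZ\|_{P_1}^{P_1}\lesssim B^sV.
$$

Finally, $(1-\Pi^A_\sigma)H_\sigma$ is obtained from $A^{-1}2^k(Z+Z_0)$ by a multiplier which, after a linear change of variables, is a fixed Mikhlin multiplier. By Lemma~\ref{L:flatten} and the inequalities of Minkowski and Chebyshev, the set where $\sum m_\sigma H_\sigma>\rho$ has measure
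$$
\lesssim\bigl(\rho^{-P_1}(\kappa+A^{-P_1})+\rho^{-s}2^{k-K}\bigr)B^sV.
$$
Both $A^{-P_1}$ and $2^{k-K}$ are $O_L(2^{-N})$, so this proves the proposition.
\end{proof}

\section{Closely spaced marks}\label{S:close}

Sparse level sets can be treated by the $TT^*$ argument for large values used in \cite{B,KV}. We need only the Euclidean dispersive estimate.

\begin{lemma}\label{L:TT}
There is $\beta>0$ with the following property. Let $R=2^k\leq2^K$ and $\Omega\subset\{F>\lambda\}$. If $|\Omega\cap Q|\lesssim R^\beta$ for all cubes $Q\subset\R^{1+d}$ of side $R$, then
$$
\lambda(|\Omega|/V)^{1/q}\lesssim R^C+\sum_{j\geq k}2^{-cj}D_j.
$$
\end{lemma}

\begin{proof}
Let $C_0$ be large, let $r_*\sim(\lambda/C_0)^{2/d}$ be dyadic, and put
$$
b(r):=r^{\frac d2-\beta}+C_0R^\beta r^d/\lambda.
$$
We may assume that $r_*\geq R$, by the $L^2$ bound, and that $r_*\leq4^K$, since $F\leq2^{dK}$. For $r=R,2R,\dots,r_*$ in turn, remove from $\Omega$ every dyadic $r$-cube in which the remaining measure exceeds $b(r)$. Let $\Omega_r$ be the set removed at stage $r$. It has measure $\sim b(r)$ in each removed cube.

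The kernel of a smooth cutoff to the $O(1/r)$-neighborhood of the truncated paraboloid is $O(r^{-1}\langle z\rangle^{-d/2})$. Also, $\sum_{r\leq r_*}r^{-d/2}b(r)\lesssim R^\beta$ uniformly in $C_0$. Hence, if $\Omega'$ is what remains before stage $r$ and $Q$ is an $r$-cube, Schur's test gives
\begin{equation}\label{Schur}
\int_{\Omega'\cap Q}|f|^2\lesssim R^\beta r^{-1}\|\psi_Qf\|_2^2.
\end{equation}
The same holds for subsums of $f$. Summing over $Q$ with $r=r_*$ shows that the set which is never removed has measure $O(R^\beta\lambda^{-q}V)$. If $r>2^K$, the right side of \eqref{Schur} is $O(R^\beta r^d)$, so nothing is removed once $C_0$ is large.

Let $r=2^j\leq2^K$ and let $\gamma>0$ be small. Greedily extract from $\D_j$ at most $r^\gamma$ flat families, so that the remaining cubes have mass at most $r^{-\gamma}$ near each hyperplane. Let $F'$ and $g_j'$ correspond to the remaining cubes. By Lemma~\ref{L:square}, with $A=r^{1/8}$,
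$$
F\leq2F'+2r^{1/4}g_j+\Er(r^{-c_1}D_j)\qtq{and}g_j'\leq Cg+\Er(r^{-c_1}D_j),
$$
where $c_1>0$ does not depend on $\beta$.

The first error exceeds $\lambda/4$ on a set of measure $O(r^{-c}(D_j/\lambda)^qV)$. The part of $\Omega_r$ where $g_j\geq\lambda r^{-1/4}/8$ obeys the same bound. Indeed, $[g_j]\lesssim D_j$, the function $g_j$ is essentially constant on $r$-cubes, and $\Omega_r$ has density $O(r^{\beta-1-d/2})$ in them.

It therefore suffices to treat those cubes in which $F'\geq\lambda/4$ on at least half of $\Omega_r$. Throughout such a cube, \eqref{Schur} gives $g_j'\gtrsim\lambda b(r)R^{-\beta}r^{-d}\geq C_0$. As $g\lesssim1$, the second error is comparably large there. These cubes thus contribute
$$
\lesssim\frac{b(r)}{r^{d+1}}\Bigl(\frac{R^\beta r^{d-c_1}D_j}{\lambda b(r)}\Bigr)^qV\leq r^{(2\beta-c_1)q}(D_j/\lambda)^qV.
$$
Take $\beta$ small and sum over $j$.
\end{proof}

\begin{lemma}\label{L:block}
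For each $\delta>0$ there is $\eps>0$ so that the following holds. Suppose that for every $\theta\in S$, the set $M=M(\theta)\cap[1,L]$ obeys $\#M\geq\delta L$ and $|M|_{L'}\geq(1-\eps)L$. Then
$$
D_0\lesssim2^{CL}+\sum_{j\geq L}2^{-cj}D_j,
$$
with constants depending on $\delta$ and $L'$, but not on $L$.
\end{lemma}

\begin{proof}
We may assume that $K\geq2L$, since otherwise $F\lesssim2^{2dL}g$. Choose $j_0\in[0,L]$ to minimize $\#(M\cap[1,j_0])-\delta j_0/2$. Then $k:=L-j_0\geq\delta L/2$, and every interval $(j_0,j]$ with $j\leq L$ contains at least $\delta(j-j_0)/2$ marks. Split $S$ according to $j_0$ and use Lemma~\ref{L:square}(c). At the cost of a factor $2^{\eta L}$, with $\eta$ as small as we please, we may work in a cube of level $j_0$.

Rescale this cube and put $R=2^k$. By \eqref{mass}, we now have
\begin{equation}\label{Frostman}
m_\sigma\lesssim\ell_\sigma^{\delta/2}\qtq{whenever}\ell_\sigma\geq1/R.
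\end{equation}
Moreover, Proposition~\ref{P:overlap}(b) applies with $\kappa\lesssim R^{-1+O(\eps/\delta)}$.

We estimate $|\{F>\lambda\}|$. By the $L^2$ bound, we may assume that $\lambda\geq CR^{d+1}$. Let $\tilde f$ be a part of $f$ at level $k$ with heights $O(a)$, and let $Q$ be an $R$-cube. Slicing its spectrum along translates of the paraboloid expresses $\psi_Q\tilde f$ as an average of functions $e(\nu t)\U h$ with
$$
|h|\lesssim R^d\sum_{\tau\in\D_k}(am_\tau)^{1/2}\chi_{C\tau},\qtq{so that}\|h\|_2^2\lesssim R^da.
$$
By \eqref{ext}, the part with heights at most $a_0:=\lambda R^{-d+\beta/q}$ exceeds $\sqrt\lambda/3$ on a set of measure $O(R^\beta)$ in each $Q$. Lemma~\ref{L:TT} handles the corresponding subset of $\{F>\lambda\}$. Heights above $\lambda R$ are handled by \eqref{tall}.

There remain $O(k)$ parts $\tilde f$, each with heights $\sim a\in[a_0,\lambda R]$. For these we must estimate $\Omega:=\{|\tilde f|^2>c\lambda/k^2\}$. We claim that for some $c_2=c_2(\delta)>0$,
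\begin{equation}\label{local}
|\Omega\cap Q|\lesssim R^{-c_2}(R^da/\lambda)^q.
\end{equation}
Fix $0<\gamma\ll\beta(q-q_1)$. The cubes with $m_\tau\leq R^{\gamma-d}$ give $\|h\|_\infty^2\lesssim R^{d+\gamma}a$. As $R^da/\lambda\geq R^{\beta/q}$, the first estimate in \eqref{ext} suffices for them. The other cubes have total volume at most $R^{-\gamma}$. For these, use the second estimate in \eqref{ext}. We gain a power of $R$ from this volume bound when $|I|\geq R^{-\gamma/2}$, and from \eqref{Frostman} when $I$ is smaller. This proves \eqref{local}.

Put $w_\tau=\Phi(r_\tau/a)$, $w=\sum m_\tau w_\tau$, and $\rho=R^{-\eps/(3P)}$. By \eqref{part}, $|\tilde f_\tau|^2\lesssim am_\tau w_\tau$. Lemma~\ref{L:refined} and \eqref{tall} therefore give
$$
\int_{w\leq\rho}|\tilde f|^p\lesssim R^\eta\rho^{q-1}D_k^qV,
$$
which is acceptable for $\eta$ small. On the other hand, $g/a\ll\rho$. By Proposition~\ref{P:overlap} with $k'=k$, the number of $R$-cubes meeting $\{w>\rho\}$ is
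$$
\lesssim R^{-d-2+O(\eps/\delta)}(D_k/a)^qV.
$$
As $dq=d+2$, \eqref{local} shows that they contribute $O(R^{-c_2+O(\eps/\delta)}(D_k/\lambda)^qV)$ to $|\Omega|$. It remains to choose $\eps\ll c_2\delta$.
\end{proof}

\begin{proposition}\label{P:close}
For each $C_*\geq1$ there are $L_*,c,C$ so that the following holds. Suppose that for some $k$ and every $\theta\in S$, the set $M=M(\theta)\cap[1,k]$ obeys $\#M\geq n$ and $|M|_{L_*}\leq C_*n$. Then
$$
D_0\lesssim2^{Cn}+2^{-cn}D.
$$
\end{proposition}

\begin{proof}
Let $\delta=1/(4C_*)$ and take $\eps$ from Lemma~\ref{L:block}. Choose $I$ with $(1+\eps\delta/2)^I>C_*$, and a rapidly increasing sequence $1=L_0,\dots,L_I=L_*$ in which each term divides the next. For each $\theta$, some consecutive terms $L'<L$ obey $|M|_L\leq(1+\eps\delta/2)|M|_{L'}$. After splitting $S$, we may assume that they do not depend on $\theta$.

Cover $M(\theta)$ greedily from the left by \emph{blocks} $[j,j+L)$, each starting at a mark. Call a block \emph{good} if its set $M'$ of marks obeys $\#M'\geq2\delta L$ and $|M'|_{L'}\geq(1-\eps/2)L$. At most $C_*n/L$ blocks meet $M$. Of these, at least $n/(2L)$ satisfy the first condition and at most $n/(4L)$ fail the second. So at least $n/(4L)$ are good.

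Let $B(a,b)$ be the supremum of $D(S',\sigma)$ over cubes $\sigma$ and sets $S'\subset S$ with this property: for each $\theta\in S'$, at least $a$ of the first $b$ blocks that start at or after the level of $\sigma$ are good. Then $B(a,b)\leq D$, and $B(a,0)=0$ for $a>0$.

Let $a>0$. By Lemma~\ref{L:square}(c), we can pass from $\sigma$ to the end of the current block, if there is one, and then to the next marked cubes. This costs $O_\eta(2^{\eta L})$. Now split $S'$ according to whether the new block is good. If it is, apply Lemma~\ref{L:block}; if not, cross it using Lemma~\ref{L:square}(c). For any $\eta>0$ and $L$ sufficiently large, we obtain
$$
B(a,b)\leq2^{CL}+2^{\eta L}\Bigl(B(a,b-1)+\sum_{i\geq1}2^{-cLi}B(a-2i,b-1)\Bigr),
$$
with $c=c(\delta,L')$. Induction on $b$ gives
$$
B(a,b)\leq2^{(C+2)Lb}+2^{2\eta Lb-cLa/4}D.
$$
Take $\eta=c\delta/16$, $a=n/(4L)$, and $b=\lceil C_*n/L\rceil$.
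\end{proof}

\section{Widely spaced marks}\label{S:far}

\begin{lemma}\label{L:far}
Suppose that each $\theta\in S$ has at most $n$ marks in $[1,2k]$, where $n\geq1$, and that $|M(\sigma)|_L\geq N$ for all $\sigma\in\D_k$. Suppose also that \eqref{dec} holds with constant $B_0$ for functions adapted to the cubes of $\D_k$ that meet $S$. Then for $1<s\leq q$ and $0<\rho<1$,
$$
F\leq\rho^{-1}2^{Cn}g+\Er\bigl(2^{-n}D+n^C\rho^cB_0D_k\bigr)+\Er_s\Bigl(n^C\bigl(\rho^{-3P}2^{-c_0N+C(s-1)n}\bigr)^{1/s}D\Bigr).
$$
Here $P=P(L)$, while $c$ and $C$ depend on neither $s$ nor $L$.
\end{lemma}

\begin{proof}
If $2k>K$, apply Lemma~\ref{L:square}(a) at level $K$. Otherwise, put $G_\sigma=g_{2k,\sigma}/m_\sigma$ for $\sigma\in\D_k$. Applying Lemma~\ref{L:square}(a) in $\sigma$ and convolving with $\omega_\sigma$ gives
\begin{equation}\label{rG}
r_\sigma\lesssim AG_\sigma+\Er(C^nA^{-c}D).
\end{equation}

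We estimate the measure of $\Omega:=\{\lambda<F\leq2\lambda,\ F>\rho^{-1}2^{Cn}g\}$, using tiles of level $k$. Let $C''\gg C'\gg1$. We discard the tiles of height below $2^{-C'n}\lambda$ using Lemma~\ref{L:flat}(c), and those of height above $2^{C'n}\lambda$ using \eqref{tall}. By \eqref{rG} and $[G_\sigma]\lesssim D$, few of the remaining tiles have $G_\sigma(z_T)\notin[2^{-C''n}\lambda,2^{C''n}\lambda]$. We discard these too, estimating their sum in $L^2$ via \eqref{part}. Each discarded part exceeds $\sqrt\lambda/10$ only on a set of measure $O((2^{-n}D/\lambda)^qV)$.

This leaves $O(n^2)$ parts $\tilde f$, each with heights $\sim a$ and $G_\sigma(z_T)\sim h$. We must estimate each at the level $\lambda'=c\lambda/n^4$. Put $w_\sigma=\Phi(G_\sigma/h)$ and $w=\sum m_\sigma w_\sigma$, and tile space-time by cubes $Q$ of side $4^k$. The functions $G_\sigma$, $w_\sigma$, and $g$ vary slowly at this scale, and $\psi_Q\tilde f_\sigma$ is still adapted to $\sigma$. By \eqref{part},
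$$
|\psi_Q\tilde f_\sigma|^2\lesssim am_\sigma w_\sigma(z_Q).
$$
By hypothesis and \eqref{tall}, the cubes with $w(z_Q)\leq\rho$ contribute
$$
\lesssim(B_0/\lambda')^q(a\rho)^{q-1}\sum\|\tilde f_\sigma\|_2^2\lesssim\rho^{q-1}(B_0D_k/\lambda')^qV.
$$

For the other cubes we use $L^2$. If $Q$ contains the center of one of our $\sigma$-tiles, then $\int_{CQ}r_\sigma\lesssim h|Q|$ by local orthogonality. Together with \eqref{part}, this gives $\int_Q|\tilde f|^2\lesssim h|Q|$ for every $Q$. On cubes meeting $\Omega$ we have $g\ll\rho h$. So, by Proposition~\ref{P:overlap}(a), those with $w(z_Q)>\rho$ contribute
$$
\lesssim\frac h{\lambda'}\,\rho^{-3P}2^{-c_0N}(D/h)^sV\lesssim n^4\rho^{-3P}2^{-c_0N+C''(s-1)n}(D/\lambda)^sV.
$$
Summing over the parts and over dyadic $\lambda$ proves the lemma.
\end{proof}

Different frequencies may have their marks at unrelated levels, so the hypotheses of Lemma~\ref{L:far} need not hold for any $k$. The next proposition removes this difficulty. Fix $1<s\leq q$, a large integer $n$, and a normalized family. Say that $S'\subset S$ is \emph{controlled in $\sigma$, with exponent $c$}, if the restriction of the family to $S'$ obeys
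$$
F_\sigma\leq2^{Cn}g_\sigma+\Er(2^{-cn}m_\sigma D)+\Er_s(2^{-cn}m_\sigma D).
$$

\begin{proposition}\label{P:reduce}
There is $C_1=C_1(d)$ with the following property. Call $(S',j,k)$ \emph{regular} if each $\theta\in S'$ has at least $n$ marks in $(j,k]$ and at most $C_1n$ marks in $(j,2k-j]$. Suppose that for every regular triple, $S'$ is controlled in every $\sigma\in\D_j$ with exponent $c$. Then $S$ is controlled in the unit cube, with an exponent $c'>0$ independent of $n$.
\end{proposition}

In the irregular cases, we will split $f$ into pieces whose peaks are nearly disjoint. Two observations will be used. First, suppose that $f$ is the sum of $O(T)$ subsums $f^i$, each of mass $O(1/T)$, and put $F^i=|f^i|^2$. If
\begin{equation}\label{pair}
\min(F^i,F^{i'})\leq Ag+\Er(T^{-5}D)\qtq{for all}i\neq i',
\end{equation}
then separating the largest term from the others gives
\begin{equation}\label{disjoint}
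F\lesssim\max_iF^i+T^2Ag+\Er(T^{-1}D)\lesssim T^2Ag+\Er(T^{\frac1q-1}D).
\end{equation}
Second, partition space-time into cubes or into parallel segments, and let $\bar F$ be the average of a function $F\geq0$ over each cell. If $G\geq0$ is comparable to a constant on each cell, then
\begin{equation}\label{cells}
\min(F,G)\leq A\bar F+\Er(A^{-1/q}[G]),
\end{equation}
because $\{F>A\bar F\}$ has density at most $1/A$ in every cell.

\begin{lemma}\label{L:level}
There is $C_2=C_2(d)$ so that for $1\leq T\leq2^n$, we can partition $S$ into $O(T)$ sets $S_i$ and a remainder, as follows. For each $i$ there is a level $j_i$ so that every $\theta\in S_i$ has between $n$ and $C_2n$ marks in $[1,j_i]$. The remainder obeys $F\leq2^{Cn}g+\Er(T^{-c}D)$.
\end{lemma}

\begin{proof}
Those $\theta$ with fewer than $n$ marks go into the remainder, by Lemma~\ref{L:square}(a). For the others, let $j(\theta)$ be the $n$-th mark. Choose $O(T)$ levels $0=j_0<j_1<\dots$, ending with $K$, so that each set $\{j_{i-1}<j(\theta)<j_i\}$ has mass at most $1/T$. Among the $\theta$ with $j_{i-1}<j(\theta)\leq j_i$, let $S_i$ consist of those with at most $C_2n$ marks in $[1,j_i]$. The rest have $j(\theta)<j_i$, so they define a subsum $f^i$ of mass at most $1/T$.

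Let $i<i'$ and $j=j_i$. Up to level $j$, the frequencies of $f^{i'}$ have fewer than $n$ marks, while those of $f^i$ have more than $C_2n$. By Lemma~\ref{L:square} and \eqref{mass},
$$
F^{i'}\leq A_1g_j^{i'}+\Er(C^nA_1^{-c}D)\qtq{and}g_j^i\leq Cg+\Er(2^{-cC_2n}D).
$$
By \eqref{cells}, with cubes of side $2^j$,
$$
\min(F^i,g_j^{i'})\lesssim A_2g_j^i+\Er(A_2^{-1/q}D).
$$
Choose $A_1$ and then $A_2$ to be large powers of $2^n$, and then choose $C_2$ large. This gives \eqref{pair}, and \eqref{disjoint} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:reduce}]
Let $0<\eps_1\ll\eps_2\ll\eps\ll c$ and $n_1=\lfloor\eps n\rfloor$. Apply Lemma~\ref{L:level} with parameters $(n_1,2^{\eps_1n})$, and then to each resulting set with parameters $(2n,2^{\eps_2n})$. The remainders are acceptable. It suffices to control each final set with an exponent independent of $\eps_1$ and $\eps_2$. Such a set comes with levels $j<k$. Its elements have between $n_1$ and $C_2n_1\leq n$ marks in $[1,j]$, and between $2n$ and $2C_2n$ marks in $[1,k]$.

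The elements with at most $C_1n$ marks in $(j,2k-j]$ form a regular triple. For these, Lemma~\ref{L:square}(a) gives
$$
F\leq2^{Cn_1}\sum_{\sigma\in\D_j}F_\sigma*\omega_\sigma+\Er(2^{-n_1}D),
$$
and the hypothesis applies because $\eps\ll c$.

Consider the other elements and put $k'=\min(2k-j,K)$. After splitting into $2^d$ classes, we may assume that distinct cubes of level $j$ are $2^{-j}$-separated. By \eqref{mass}, we can group these cubes into $O(T)$ subsums $f^i$ of mass $O(1/T)$, where $T=2^{n_1}$. We will verify \eqref{pair} in four steps. First, by Lemma~\ref{L:square}(a),
\begin{equation}\label{S1}
F^i\leq A_1g_k^i+\Er(C^nA_1^{-c}D).
\end{equation}
Second, with $\tau,\tau'\in\D_k$ ranging over groups $i$ and $i'$, respectively,
\begin{equation}\label{S2}
\mu:=\min(g_k^i,g_k^{i'})\lesssim A_2^2\sum m_\tau m_{\tau'}\min(r_\tau,r_{\tau'})+\Er(A_2^{-c}D).
\end{equation}
To see this, fix $1<b<q$ and put $U=(\sum_{\D_k}m_\tau r_\tau^b)^{1/b}$, so that $[U]\lesssim D$. Unless $\mu\lesssim A_2^{1/b-1}U$, the terms with $r_\tau>A_2\mu$ contribute at most $\mu/4$ to either sum. In that case, the cubes with $r_\tau\geq\mu/4$ have mass at least $1/(2A_2)$ in each group, which gives \eqref{S2}.

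Third, fix $\tau,\tau'$ and put $v=\xi_\tau-\xi_{\tau'}$. As $|v|\geq2^{-j}$, we have $t_0:=2^{k'}/|v|\leq4^k$. So $r_{\tau'}$ is essentially constant on segments of duration $t_0$ parallel to $(1,-2\xi_{\tau'})$. Using these as cells in \eqref{cells} gives
\begin{equation}\label{S3}
\min(r_\tau,r_{\tau'})\leq A_3\bar r_\tau+\Er(A_3^{-1/q}D).
\end{equation}

Fourth, we estimate $\bar r_\tau$. Along these segments, the frequencies of $f_\tau$ are
$$
\nu-2\xi_{\tau'}\cdot\xi=\text{const}+2v\cdot\xi+O(4^{-k}),
$$
and $4^{-k}\leq1/t_0$. Sort the cubes of $\D_{k'}$ in $\tau$ into flat families, according to slabs of width $2^{-k'}$ perpendicular to $v$. The corresponding subsums are almost orthogonal on our segments. Apply Lemma~\ref{L:square}(a) to each of them and sum. Then apply Lemma~\ref{L:square}(b) in $\tau$ to $g_{k',\tau}$, noting that there are at least $(C_1-2C_2)n$ marks in $(k,k']$. As $g_\tau$ varies slowly along the segments, we get
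\begin{equation}\label{S4}
\bar r_\tau\lesssim A_4\,g_\tau/m_\tau+\Er\bigl((A_4^{-c}+A_42^{-c(C_1-2C_2)n})D\bigr).
\end{equation}

The constants in \eqref{S1}--\eqref{S4} depend only on $d$. Choose $A_1,\dots,A_4$ in turn to be large powers of $2^n$, and then choose $C_1$ large. This proves \eqref{pair} with error $\Er(2^{-5n}D)$, and \eqref{disjoint} completes the proof.
\end{proof}

\section{The endpoint Strichartz estimate}

\begin{proof}[Proof of Theorem~\ref{T:dec}{\upshape(a)}]
For $\Lambda\geq0$, let $\mathbf P(\Lambda)$ be the following assertion: for every tower, \eqref{dec} holds with constant $O(2^{\Lambda N_0})$ if only cubes with at most $N_0$ marks occur. To prove such a bound, it suffices to estimate $[F]$ for normalized families. Indeed, as in \cite{Du}, we may take
$$
m_\theta=\frac{\|f_\theta\|_\infty^2}{2\sum\|f_{\theta'}\|_\infty^2}+\frac{\|f_\theta\|_2^2}{2\sum\|f_{\theta'}\|_2^2}
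$$
and multiply $f$ by a constant. By Lemma~\ref{L:flat}(c) and the $L^2$ bound, $\mathbf P(\Lambda)$ holds for large $\Lambda$. We will find $\eps_0=\eps_0(d)>0$ so that $\mathbf P(\Lambda+\eps_0)$ implies $\mathbf P(\Lambda)$. After finitely many steps this gives $\mathbf P(0)$, which is the theorem.

Assume $\mathbf P(\Lambda+\eps_0)$. Let $D_*\geq1$ be the least admissible constant in $\mathbf P(\Lambda)$ when $K$ is restricted to $K\leq K_0$. It is finite, and we must bound it independently of $K_0$. Fix a tower $\mathcal T$, a set $S$ of cubes with at most $N_0$ marks in $\mathcal T$, and a normalized family on $S$. We may take $D\sim2^{\Lambda N_0}D_*$. Choose a second tower that is balanced for $m$; marks refer to this one unless we say otherwise.

We verify the hypothesis of Proposition~\ref{P:reduce} with $s=q$. Take a regular triple and rescale the cube $\sigma$, so that $j=0$. Put $M=M(\theta)\cap[1,k]$. Let $C_*\gg C_1/c_0$ and take $L_*$ from Proposition~\ref{P:close}. That proposition controls the $\theta$ with $|M|_{L_*}\leq C_*n$, unless $D\leq2^{Cn}$.

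Split the other $\theta$ into $O(n)$ sets according to the value of
$$
i:=\min\bigl\{C_1n,\ \text{the number of $\mathcal T$-marks of $\theta$ in }[1,k]\bigr\}.
$$
On each such set, $D_k\lesssim2^{-\Lambda i}D$ by the definition of $D_*$. Applying $\mathbf P(\Lambda+\eps_0)$ to one tower or the other, we may take $B_0\lesssim2^{(\Lambda+\eps_0)i}$ in Lemma~\ref{L:far}. Hence
$$
B_0D_k\lesssim2^{\eps_0C_1n}D.
$$
Now apply Lemma~\ref{L:far} with $C_1n$ in place of $n$, and with $L=L_*$, $N=C_*n$, and $\rho=2^{-n/P}$. The last error is exponentially small in $n$ by the choice of $C_*$. So is the first, provided $\eps_0\ll1/(C_1P)$. This condition depends only on $d$.

Proposition~\ref{P:reduce} now yields $[F]\lesssim2^{Cn}+2^{-cn}D$. This is trivially true as well when $D\leq2^{Cn}$. Taking the supremum over all data, we find that
$$
D_*\leq C2^{Cn}+C2^{-cn}D_*
$$
for all large $n$, with constants independent of $n$ and $K_0$. Choosing $n$ large proves $\mathbf P(\Lambda)$.
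\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dec}{\upshape(b)}]
By part (a), we now have $D,B_0\lesssim1$. Apply Lemma~\ref{L:far} to a regular triple with $L=1$, $N=n$, $\rho=2^{-c_0n/(12P)}$, and an exponent $s_0$ so close to $1$ that $C(s_0-1)C_1\leq c_0/2$. Proposition~\ref{P:reduce} then shows that every normalized family obeys
$$
F\leq2^{Cn}g+\Er(2^{-cn})+\Er_{s_0}(2^{-cn})
$$
for all large $n$. In particular, the part of $\{g\leq2^{-2Cn}\}$ where $F>2^{-cn/2}$ has measure $O(2^{-cn/2}V)$. Combining this with $\int F\lesssim V$ and $[F]\lesssim1$ gives
\begin{equation}\label{small g}
\int_{g\leq\rho}F^s\lesssim\rho^{c(s)}V\qtq{for}1<s<q\text{ and }\rho>0.
\end{equation}

Given slow weights, put $w=\sum m_\theta w_\theta$. For $a,b\in\Z$, and with $\mathcal S$ as in \eqref{synth}, let
$$
\mathcal S_{a,b}(u_\theta):=\chi_{\{w\sim2^a\}}\,\mathcal S\bigl(u_\theta\chi_{\{w_\theta\sim2^{a+b}\}}\bigr).
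$$
Suppose that $|u_\theta|\leq\chi_{\Omega_\theta}$, where $\Omega_\theta\subset\{w_\theta\sim2^{a+b}\}$. Up to constants, the resulting family can be normalized with $V=\sum m_\theta|\Omega_\theta|$. Slowness gives $\chi_{\Omega_\theta}*\omega_\theta\lesssim(2^{-a-b}w_\theta)^{1/2}$, and so $g\lesssim2^{-b/2}$ where $w\sim2^a$. Thus \eqref{small g} is a restricted type estimate for $\mathcal S_{a,b}$. By the Marcinkiewicz theorem,
$$
\|\mathcal S_{a,b}\|_{L^{2s}(m\otimes dz)\to L^{2s}}\lesssim\min(1,2^{-cb})\qtq{for}1<s<q.
$$
Take $u_\theta=f_\theta/\sqrt{m_\theta}$, sum the $2s$-th powers over $a$, and use the triangle inequality in $b$. This proves \eqref{W} with
$$
B^{1/(2s)}\lesssim\sum_{b\in\Z}2^{\alpha b/(2s)}\min(1,2^{-cb}),
$$
which is finite for small $\alpha>0$. The induction on the dimension is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By density, a change of time variable, and Galilei invariance, it suffices to treat
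$$
u(t,x)=\sum_{\xi\in\Gamma^*\cap[0,N)^d}a_\xi\,e(x\cdot\xi+t|\xi|^2),\qquad\sum|a_\xi|^2=1,
$$
where $\Gamma^*$ is the dual lattice and $N=2^K$ is large. Let $Q=[0,N^2]^{1+d}$ and put
$$
f(t,x):=\psi_Q(t,x)\,u(t/N^2,x/N).
$$
Each $\theta\in\D_K$ contains $O_\Gamma(1)$ of the points $\xi/N$. So $f$ is a sum of adapted functions with $\sum\|f_\theta\|_\infty^2\lesssim1$ and $\sum\|f_\theta\|_2^2\lesssim|Q|$. By periodicity in $x$ and \eqref{dec},
$$
\bigl|\{(t,x)\in[0,1]\times\T_\Gamma:|u|>\lambda\}\bigr|\lesssim|Q|^{-1}\bigl|\{|f|>c\lambda\}\bigr|\lesssim\lambda^{-p},
$$
which proves the theorem.
\end{proof}

\end{document}
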